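\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}[corollary]{Lemma}
\newtheorem{proposition}[corollary]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Half}{\mathbb H}
\newcommand{\onearm}{\pi_1^+}
\newcommand{\darm}{\pi_\diamond}
\newcommand{\conn}{\leftrightarrow}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title{An Exact Half-Strip Observable and the Half-Plane One-Arm Probability\\
for Critical Random-Cluster Models with $1\le q\le4$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to constants, the half-plane one-arm probability of the
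critical random-cluster model on the square lattice with free boundary
conditions, for every $1\le q\le4$.  For $q<4$, the probability of an arm
from scale $r$ to scale $R$ has order $(r/R)^{\sigma}$, where
$\sigma=\frac2\pi\arcsin(\sqrt q/2)$.  This extends a theorem of Zhou for
Bernoulli percolation.  For $q=4$, the probability of an arm from the origin
to distance $R$ has order $(\log R)/R$.  This disproves the order $1/R$
expected by Duminil-Copin, Manolescu and Tassion.  The proof rests on an
exact formula, in terms of Bethe roots, for the mean number of vertices at
the end of a half-strip that are connected to its wired side.  No scaling
limit is used.
\end{abstract}

\tableofcontents

\section{Introduction}

The half-plane one-arm probability measures how often a large critical
cluster reaches a given point of a flat boundary.  In the random-cluster
model it also governs the boundary correlations of the Potts model.  A
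scaling limit can identify its exponent, but leaves a subpolynomial factor
undetermined.

Let $\phi^0_\Half$ be the critical random-cluster measure with cluster weight
$q$ and free boundary conditions on $\Half=\Z\times\Z_{\ge0}$.  Put
$\Lambda_R=[-R,R]^2$, and write $A_1^+(r,R)$ for the event that an open path
connects $\partial\Lambda_r$ to $\partial\Lambda_R$.  We prove the following.

\begin{theorem}\label{thm:main}
Let $1\le q\le4$ and $\sigma=\frac2\pi\arcsin(\sqrt q/2)$.  Uniformly over
integers $1\le r<R$, with constants depending only on $q$,
\[
 \phi^0_\Half\bigl(A_1^+(r,R)\bigr)\asymp
 \begin{cases}
  \left(\dfrac rR\right)^{\sigma},&1\le q<4,\\[3mm]
  \dfrac rR\,\dfrac{\log 2R}{\log 2r},&q=4.
 \end{cases}
\]
The same estimates hold in a half-plane bounded by a diagonal of $\Z^2$.
\end{theorem}

The case $q=1$, where $\sigma=1/3$, is the main theorem of Zhou \cite{Z}.  It
is derived there from a strip formula of Ikhlef and Ponsaing \cite{IP}, which
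is special to loop weight one.  The case $q=2$ is due to Duminil-Copin,
Hongler and Nolin \cite{DHN}.  To our knowledge, all other cases are new.
Duminil-Copin, Manolescu and Tassion \cite{DMT} compared the exponent with
$1/2$.  They also asked for a proof that
$\phi^0_\Half(0\conn\partial\Lambda_R)\asymp1/R$ at $q=4$
\cite[Question~1, first part]{DMT}.  Theorem~\ref{thm:main} shows that this
is false by a factor $\log R$.

The value of $\sigma$ was predicted by Cardy \cite{Ca}.  Recent preprints
give convergence of interfaces to SLE for $1\le q\le4$ \cite{O1}, and of
loops to $\mathrm{CLE}_4$ for $q=4$ \cite{ADHLM}.  Such convergence is the
usual route to estimates of the form $R^{-\sigma+o(1)}$.  It cannot
distinguish $1/R$ from $(\log R)/R$.  The preprint \cite{O2} obtains a pure
power law for a bulk quantity, the length of the interface, when $q<4$.  We
use none of these results.  Boundary logarithms of the kind found at $q=4$
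were predicted for the open Heisenberg chain in \cite{AQ,BBJ}.

We follow the plan of \cite{Z}: solve a problem on an odd-width strip, then
transfer the answer by crossing estimates.  The observable is different.  We
take a half-strip of width $L$ with one wired side, and let $m_L$ be the mean
number of vertices on its free end that are connected to that side.  For
every $0<q\le4$, we show that $m_L$ is the sum of one elementary function
over the ground-state Bethe roots.  We then locate these roots well enough to
obtain $m_L\asymp L^{1-\sigma}$ for $q<4$, and a two-term expansion starting
with $\pi^{-2}\log^2L$ for $q=4$.

The transfer to the half-plane has two difficulties.  At $q=4$, no single
scale carries a positive fraction of $m_L$, so we must estimate increments of
$m_L$.  Moreover, the solvable strip runs along a diagonal of the lattice,
while $\Half$ is bounded by an axis.  Both difficulties are resolved by
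identities for the winding of an interface.

Section~2 sets up the half-strip and its link patterns.  Section~3 proves the
formula for $m_L$, and Section~4 finds its asymptotics.  Section~5 deduces
the arm estimate for a diagonal boundary.  Section~6 changes the direction of
the boundary and completes the proof.

We rely on the basic theory of the model \cite{Gr} and on the crossing
theorem of \cite{DST}, stated in Section~5.  Several known ideas are adapted
and proved in the form we need.  They are Sutherland's commutation argument
\cite{Su}, the coordinate Bethe ansatz for the open chain \cite{ABBBQ},
continuation from the free-fermion point \cite{YY}, the integral equation for
the counting function \cite{DdV}, and Smirnov's parafermionic relation
\cite{Sm}.  Rigorous control of Bethe roots by a continuity argument appears,
for the periodic model, in \cite{DKKMT}.

\section{Random-cluster events and strip connectivities}

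For $0<q\le4$, write
\[
 n=\sqrt q=2\cos\gamma,\qquad 0\le\gamma<\frac\pi2,\qquad
 t=e^{\mathrm i\gamma},\qquad \nu=\frac{2\gamma}\pi=1-\sigma .
\]
Section~3 also uses the endpoint $\gamma=\pi/2$, where $n=0$.  The constants
$c,C>0$ depend only on $q$ and may change from line to line.

On a finite graph $G$ with boundary condition $\xi$, the critical measure
$\phi_G^\xi$ gives a set $\omega$ of open edges a weight
$n^{|\omega|}q^{k(\omega^\xi)}$.  Here $k(\omega^\xi)$ counts clusters after
the vertices wired by $\xi$ have been identified.  The superscript $0$ means
that nothing is wired.  For $q\ge1$, free measures on infinite graphs are
increasing limits of finite ones.

Let $\mathbb L_\diamond=\{(x,y)\in\Z^2:x+y\text{ even}\}$, with edges in the
directions $(\pm1,\pm1)$.  It is a rotated square lattice, and the points
with $x+y$ odd form its dual.  Put
$\Half_\diamond=\mathbb L_\diamond\cap\{y\ge0\}$.  We write
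\[
 \onearm(r,R)=\phi^0_\Half\bigl(A_1^+(r,R)\bigr),\qquad
 \onearm(R)=\phi^0_\Half(0\conn\partial\Lambda_R),
\]
and define $\darm(r,R)$ and $\darm(R)$ in the same way on $\Half_\diamond$.

\begin{definition}
Let $L=2M+1\ge3$.  Let $G_{L,h}$ be the part of $\mathbb L_\diamond$ in
$[0,L]\times[0,2h]$.  Wire its left side $W$, leave the other three sides
free, and call the resulting measure $\phi_{L,h}$.  For $1\le j\le M$, put
$U_j=(2j,0)$ and
\[
 p_L(j)=\lim_{h\to\infty}\phi_{L,h}(U_j\conn W),\qquad
 m_L=\sum_{j=1}^Mp_L(j).
\]
The limit exists by Proposition~\ref{prop:PF}.
\end{definition}

We recall the loop representation.  Each unit square, called a \emph{tile},
has a primal and a dual diagonal, exactly one of which is open.  Draw in it
the two quarter circles that join midpoints of adjacent sides and avoid the
open diagonal.  Outside the rectangle, add half circles of radius $1/2$
centred at
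\[
 (0,2k-1),\ (L,2k-1)\quad(1\le k\le h),\qquad
 (2j,0),\ (2j,2h)\quad(1\le j\le M).
\]
We obtain closed loops and one curve $\Gamma$ from $(1/2,0)$ to $(1/2,2h)$.
By Euler's formula, $\phi_{L,h}(\omega)$ is proportional to $n$ raised to the
number of loops.  The half circle around a primal vertex lies on $\Gamma$
exactly when that vertex is connected to $W$.  The half circle around the
dual vertex $(0,2k-1)$ lies on $\Gamma$ exactly when that vertex is
dual-connected to one of the three free sides.

A \emph{link pattern} on $\{1,\ldots,L\}$ consists of $M$ noncrossing arcs
and one unpaired site, the \emph{defect}, which no arc surrounds.  Let $V_L$
be the complex vector space with these patterns as a basis.  The
Temperley--Lieb generator $e_i$ joins the strands ending at $i$ and $i+1$ and
creates a new arc $(i,i+1)$.  A closed loop is replaced by a factor $n$.  Put
\[
 H=e_1+\cdots+e_{L-1}.
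\]
Let $T$ be the operator on $V_L$ that attaches two rows of $L$ tiles, closed
by a half circle at each side, and sums over all fillings.

Gluing two patterns $\beta,\alpha$ gives a curve joining the defects and some
number $l$ of loops.  Set $\langle\beta,\alpha\rangle=n^l$.  Each $e_i$ is
symmetric for this bilinear form.  Let $\beta_0$ be the pattern with defect
$1$ and arcs $(2j,2j+1)$, $1\le j\le M$.  It describes both ends of
$G_{L,h}$.  Let $\beta_j$ be obtained from $\beta_0$ by replacing the arc
$(2j,2j+1)$ by $(1,2j)$, so that the defect moves to $2j+1$.

\section{The half-strip formula}

\subsection{Perron--Frobenius interpretation}

The entries of $H$ are nonnegative, and those off the diagonal do not depend
on $n$.  The planar diagram made of $\beta$ and the mirror image of $\alpha$
is a word in the $e_i$, and it sends $\alpha$ to $\beta$ up to loops.  Hence
$H$ is irreducible for every $n\ge0$.  Its top eigenvalue is therefore
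simple, with a positive eigenvector $\Psi$ that can be chosen analytic in
$n$.

\begin{lemma}\label{lem:commute}
For $n>0$, the matrix $T$ is primitive and commutes with $H$.
\end{lemma}

\begin{proof}
Let $\mathsf a$ be the tile joining west to north and south to east.  Let
$\mathsf b$ be the other tile, and put $\mathsf x=\mathsf a+\mathsf b$.  A
row of $\mathsf b$ tiles above a row of $\mathsf a$ tiles gives
$n\,\mathrm{Id}$.  Changing the upper tile in column $i+1$ gives $ne_i$.
Thus $T\ge n(\mathrm{Id}+H)$ entrywise, and $T$ is primitive.

Consider two adjacent tiles $\mathsf{xx}$ of one row, in columns $i,i+1$.
Let $\Xi$ be the diagram that joins west to east, the two northern ends to
each other, and the two southern ends to each other.  Inspection of the four
fillings shows that attaching $e_i$ above gives $(n+2)\mathsf{ba}+\Xi$.
Attaching it below gives $(n+2)\mathsf{ab}+\Xi$.  The difference is
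$(n+2)(\mathsf{xa}-\mathsf{ax})$.  Its sum over $i$ and over both rows
telescopes, so $HT-TH=\pm(n+2)(T^{(L)}-T^{(1)})$.  Here $T^{(k)}$ is the sum
over fillings weighted by the number of $\mathsf a$ tiles in column $k$.  In
a column next to a half circle, two $\mathsf a$ tiles and two $\mathsf b$
tiles give the same diagram.  Hence $T^{(1)}=T^{(L)}=T$.
\end{proof}

\begin{proposition}\label{prop:PF}
The limit $p_L(j)$ exists and is analytic in $\gamma\in[0,\pi/2)$.  If $\Phi$
is a nonzero left eigenvector of $H$ for its top eigenvalue, then
\begin{equation}\label{eq:p-Phi}
 (n^2-1)\,p_L(j)=n\,\frac{\Phi(\beta_j)}{\Phi(\beta_0)}-1 .
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:commute}, $\Psi$ is also the Perron--Frobenius vector of
$T$.  So $T^h\beta_0$ converges to $\Psi$ after normalization.  Give each
pattern $\alpha$ a probability proportional to
$\Psi_\alpha\langle\beta_0,\alpha\rangle$.  Then $p_L(j)$ is the probability
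that the arc $(2j,2j+1)$ of $\beta_0$ lies on the curve joining the defects.
This proves existence and analyticity.

Every arc joins sites of opposite parity.  So if the curve starting at $1$
uses the arc $(2j,2j+1)$ of $\beta_0$, it reaches $2j$ first.  In that case,
replacing $\beta_0$ by $\beta_j$ creates one loop.  Otherwise it merges one
loop into the curve.  Thus
\[
 \frac{\langle\beta_j,\Psi\rangle}{\langle\beta_0,\Psi\rangle}
 =np_L(j)+\frac{1-p_L(j)}n .
\]
Finally, $\langle\,\cdot\,,\Psi\rangle$ is a nonzero left eigenvector for the
top eigenvalue, and so it is proportional to $\Phi$.
\end{proof}

\subsection{The Bethe functional}

Put
\begin{gather*}
 s(z)=1+tz,\qquad \eps(z)=z+n+z^{-1}=z^{-1}(1+tz)(1+z/t),\\
 B(z,z')=\frac1{z'}\,(1+nz+zz')\Bigl(1+\frac nz+\frac{z'}z\Bigr).
\end{gather*}
Suppose that the nonzero numbers $\zeta_1,\ldots,\zeta_M$ satisfy
$\eps(\zeta_j)\ne0$ and the Bethe equations
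\begin{equation}\label{eq:bethe-mult}
 \zeta_j^{L}\prod_{i\ne j}B(\zeta_i,\zeta_j)
 =\zeta_j^{-L}\prod_{i\ne j}B(\zeta_i,\zeta_j^{-1}),\qquad1\le j\le M.
\end{equation}
Let $g$ be a polynomial in the $z_j^{\pm1}$ and $1/\eps(z_j)$, $1\le j\le M$.
Define
\[
 \cL(g)=\sum_{\varpi}\sgn(\varpi)\,(Ag)(\varpi\boldsymbol\zeta),\qquad
 A=\prod_{j}\frac1{s(z_j)}\prod_{i<j}B(z_i,z_j).
\]
The sum is over the $2^MM!$ ways to permute the $\zeta_j$ and invert some of
them.  A transposition and a single inversion both have sign $-1$.

\begin{lemma}\label{lem:vanishing}
One has $\cL(g)=0$ in each of the following cases.
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item $g=s(z_1)g_0$, with $g_0$ invariant under $z_1\mapsto z_1^{-1}$.
\item $g=(1+nz_{i+1}+z_iz_{i+1})g_0$, with $g_0$ symmetric in $z_i,z_{i+1}$.
\item $g=z_M^Ls(z_M)g_0$, with $g_0$ invariant under $z_M\mapsto z_M^{-1}$.
\end{enumerate}
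\end{lemma}

\begin{proof}
We have $B(z^{-1},z')=B(z,z')$, and $B(z,z')(1+nz'+zz')$ is symmetric in
$z,z'$.  So $Ag$ is invariant under $z_1\mapsto z_1^{-1}$ in case (i), and
under the exchange of $z_i,z_{i+1}$ in case (ii).  In case (iii),
\eqref{eq:bethe-mult} shows that the value of $Ag$ at
$\varpi\boldsymbol\zeta$ is unchanged by inverting the last coordinate.  In
each case the terms cancel in pairs.
\end{proof}

Consider the space with a basis $|Y\rangle$ indexed by the sets
$Y=\{y_1<\cdots<y_M\}\subset\{1,\ldots,L\}$ of particle positions.  Let $Y'$
be $Y$ with $i$ and $i+1$ exchanged, and set
\[
 e_i|Y\rangle=
 \begin{cases}
  t^{-1}|Y\rangle+|Y'\rangle,& i\in Y,\ i+1\notin Y,\\
  t|Y\rangle+|Y'\rangle,& i\notin Y,\ i+1\in Y,\\
  0,&\text{otherwise.}
 \end{cases}
\]
For a link pattern $\alpha$, let $\iota(\alpha)=\sum_Yt^{d(Y)}|Y\rangle$.
Here $Y$ contains one endpoint of each arc, and $d(Y)$ counts the right
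endpoints in $Y$.  This is the usual spin representation.  The relation
$\iota e_i=e_i\iota$ is checked on the at most two arcs meeting $\{i,i+1\}$.
The map $\iota$ is injective.  Indeed, the term of $\iota(\alpha)$ with the
least sum of positions is the set of left endpoints, which determines
$\alpha$.

Define linear forms by
$\psi(|Y\rangle)=\cL(z_1^{y_1}\cdots z_M^{y_M})$ and
$\Phi_{\boldsymbol\zeta}=\psi\circ\iota$.

\begin{lemma}\label{lem:eigen}
One has
$\Phi_{\boldsymbol\zeta}\circ H=\bigl(\sum_j\eps(\zeta_j)\bigr)
\Phi_{\boldsymbol\zeta}$.
\end{lemma}

\begin{proof}
In $\psi(H|Y\rangle)$, the monomial of $Y$ is multiplied by a sum of terms.
Particle $j$ contributes $t^{-1}+z_j$ if it can move right, and $t+z_j^{-1}$
if it can move left.  Add the same terms for the blocked moves.  A move
blocked by the left end is of type (i) in Lemma~\ref{lem:vanishing}.  A move
blocked by the right end is of type (iii).  Two particles at $y,y+1$ together
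give the factor $(z_iz_{i+1})^y(1+nz_{i+1}+z_iz_{i+1})$, of type (ii).  So the
value is unchanged.  The multiplier is now $\sum_j\eps(z_j)$, which takes the
same value at every $\varpi\boldsymbol\zeta$.
\end{proof}

\subsection{Local identities for the boundary contacts}

\begin{proposition}\label{prop:contact}
Under \eqref{eq:bethe-mult},
\[
 \sum_{j=1}^M\bigl(n\Phi_{\boldsymbol\zeta}(\beta_j)
 -\Phi_{\boldsymbol\zeta}(\beta_0)\bigr)
 =(n^2-1)\,\Phi_{\boldsymbol\zeta}(\beta_0)
 \sum_{j=1}^M\Bigl(1-\frac n{\eps(\zeta_j)}\Bigr).
\]
\end{proposition}

\begin{proof}
Write $[g_1,\ldots,g_M]=\cL(g_1(z_1)\cdots g_M(z_M))$.  Put
\[
 c_y(z)=z^ys(z),\qquad r_y(z)=\frac{c_y(z)}{\eps(z)}=\frac{z^{y+1}}{1+z/t}.
\]
These functions satisfy
\begin{equation}\label{eq:c-r}
 c_y=r_{y-1}+nr_y+r_{y+1},\qquad tz^y=tr_{y-1}+r_y,
\end{equation}
and
\[
 c_y(z)r_{y+1}(z')-r_{y-1}(z)c_y(z')
 =r_y(z)r_y(z')\,\frac{zz'-1}{zz'}\,(1+nz'+zz').
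\]
Lemma~\ref{lem:vanishing}(ii) therefore gives the exchange rule
\begin{equation}\label{eq:exchange}
 [\ldots,c_y,r_{y+1},\ldots]=[\ldots,r_{y-1},c_y,\ldots].
\end{equation}
Set
\begin{align*}
 S_j(g)&=[c_2,\ldots,c_{2j-2},\,g,\,c_{2j+2},\ldots,c_{2M}],\\
 S_j'(g)&=[g,\,c_2,\ldots,c_{2j-2},c_{2j+2},\ldots,c_{2M}].
\end{align*}
By the definition of $\iota$,
\[
 \Phi_{\boldsymbol\zeta}(\beta_0)=S_j(c_{2j}),\qquad
 \Phi_{\boldsymbol\zeta}(\beta_j)=S_j'(z)+S_j(tz^{2j}).
\]
In $S_j(r_{2j+1})$, move the entry $r$ to the right by \eqref{eq:exchange}.
It arrives in the last place as $r_L$, so $S_j(r_{2j+1})=0$ by
Lemma~\ref{lem:vanishing}(iii).  Moving to the left gives
$S_j(r_{2j-1})=S_j'(r_1)$.  Also $S_j'(r_0)=0$ by
Lemma~\ref{lem:vanishing}(i).  With $P_j=S_j(r_{2j-1})$ and
$Q_j=S_j(r_{2j})$, the identities \eqref{eq:c-r} now yield
\[
 \Phi_{\boldsymbol\zeta}(\beta_0)=P_j+nQ_j,\qquad
 \Phi_{\boldsymbol\zeta}(\beta_j)=t^{-1}P_j+tP_j+Q_j=nP_j+Q_j .
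\]
Hence
\[
 n\Phi_{\boldsymbol\zeta}(\beta_j)-\Phi_{\boldsymbol\zeta}(\beta_0)
 =(n^2-1)P_j=(n^2-1)\bigl(\Phi_{\boldsymbol\zeta}(\beta_0)-nQ_j\bigr).
\]
It remains to sum over $j$.  The function $\sum_j1/\eps(z_j)$ is constant on
the points $\varpi\boldsymbol\zeta$, so
$\sum_jQ_j=\Phi_{\boldsymbol\zeta}(\beta_0)\sum_j1/\eps(\zeta_j)$.
\end{proof}

\subsection{Location of the real Bethe roots}

For $0\le\gamma\le\pi/2$ and $a=1,2$, let
\[
 \vt_a(x)=\frac1\pi\arctan\Bigl(\cot\frac{a\gamma}2\,\tanh\gamma x\Bigr).
\]
At $\gamma=0$ this means $\pi^{-1}\arctan(2x/a)$.  These functions are
analytic in $(\gamma,x)$, and continuous in $\gamma$ for the uniform norm on
$\R$.  We look for $0<x_1<\cdots<x_M$ such that
\begin{equation}\label{eq:bethe}
 2L\vt_1(x_j)-\sum_{i\ne j}\bigl(\vt_2(x_j-x_i)+\vt_2(x_j+x_i)\bigr)=j,
 \qquad1\le j\le M.
\end{equation}
Given a solution, let $\cN$ be the odd function equal to
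$\frac12+\#\{j:x_j\le x\}$ for $x>0$.  Put
\begin{gather*}
 K=\vt_2',\qquad b_0(x)=\vt_2(x)+\vt_2(2x),\\
 Z=2L\vt_1+b_0-K*\cN,\qquad u=Z-\cN .
\end{gather*}
Since $K*\cN(x)=\vt_2(x)+\sum_i(\vt_2(x-x_i)+\vt_2(x+x_i))$, the equations
\eqref{eq:bethe} say that $Z(x_j)=j$.  Thus $u$ jumps from $1/2$ to $-1/2$ at
$0$ and at each $x_j$.

We rewrite the definition of $Z$ by Fourier transform, with
$\widehat g(k)=\int g(x)e^{\mathrm ikx}dx$.  For $0<a<a'$, the classical
inverse transforms of $\sinh ak/\sinh a'k$ and $\cosh ak/\cosh a'k$ are
\begin{equation}\label{eq:fourier}
 \frac1{2a'}\,\frac{\sin(\pi a/a')}{\cosh(\pi x/a')+\cos(\pi a/a')},\qquad
 \frac1{a'}\,\frac{\cos(\pi a/2a')\cosh(\pi x/2a')}
 {\cosh(\pi x/a')+\cos(\pi a/a')}.
\end{equation}
Put $\ell=\pi/\gamma$.  All formulas at $\gamma=0$ are limits as
$\ell\to\infty$.  By \eqref{eq:fourier},
$\widehat{\vt_a'}(k)=\sinh((\ell-a)k/2)/\sinh(\ell k/2)$.  In particular,
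$\widehat K\ge0$.  Moreover,
\[
 \rho+K*\rho=\vt_1',\qquad\text{where }
 \rho(x)=\frac1{2\cosh\pi x},\quad\widehat\rho(k)=\frac1{2\cosh(k/2)}.
\]
Define $F$ by $\widehat F=\widehat K/(1+\widehat K)$, and put $b=b_0-F*b_0$.
The addition formulas give
\[
 \widehat F(k)=\frac{\sinh((\ell-2)k/2)}{\sinh((\ell-1)k/2)}\,\widehat\rho(k),
 \qquad
 \widehat{b'}(k)=\frac{\sinh((\ell-2)k/4)}{\sinh((\ell-1)k/4)}\,
 \frac{\cosh(k/4)}{\cosh(k/2)}.
\]
By \eqref{eq:fourier}, $F$ is a convolution of two nonnegative even functions
that are nonincreasing on $[0,\infty)$.  So $F$ has these properties too.
The first quotient above is at most $e^{-|k|/2}$, and therefore
\begin{equation}\label{eq:F}
 \eta:=\int F=\frac{\ell-2}{2\ell-2}\le\frac12,\qquad
 F(0)\le\frac1\pi\int_0^\infty\frac{dk}{e^k+1}=\frac{\log2}\pi .
\end{equation}
Likewise, the odd function $b$ increases to $b(\infty)=\eta$, strictly so if
$\eta>0$.

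Finally, put
\begin{gather*}
 \tau(x)=2L\int_x^\infty\rho=\frac{2L}\pi\arctan e^{-\pi x},\qquad
 D=\cN-\frac L2+\tau,\\
 w=F*u,\qquad v=b+w .
\end{gather*}
The functions $D,w,v$ are odd.  From $\rho+K*\rho=\vt_1'$ we get
\begin{equation}\label{eq:D-K}
 D+K*D=b_0-u .
\end{equation}
The inverse of $g\mapsto g+K*g$ is $g\mapsto g-F*g$.  Hence
\begin{equation}\label{eq:Z}
 D=v-u,\qquad Z=\frac L2-\tau+v .
\end{equation}

\begin{lemma}\label{lem:apriori}
Suppose that a solution of \eqref{eq:bethe} has $\|u\|_\infty\le9/8$.  Then
$Z'>0$ on $[0,x_M]$ and $1/4<\tau(x_M)\le3/2$.  Moreover, on $(0,\infty)$,
\[
 -\frac12\le u\le1,\qquad-\frac\eta2\le w\le\eta .
\]
\end{lemma}

\begin{proof}
By \eqref{eq:F},
\[
 |w'|\le2F(0)\|u\|_\infty\le\frac{9\log2}{4\pi}<\frac12 .
\]
For $x\ge0$ we have $-\tau'=L\sin(\pi\tau/L)\ge2\tau$.  Define $x_*>0$ by
$\tau(x_*)=1/4$.  Then \eqref{eq:Z} gives $Z'>0$ on $[0,x_*]$.  Since
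$Z(0)=0$ and $Z(x_j)=j$, it follows that $u\ge-1/2$ on $(0,x_*]$.

Let $-\mu_-$ and $\mu_+$ be the infimum and supremum of $u$ on $(0,\infty)$.
Both $\mu_\pm$ are at least $1/2$.  For $x>0$,
\[
 w(x)=\int_0^\infty\bigl(F(x-y)-F(x+y)\bigr)u(y)\,dy .
\]
The kernel is nonnegative and has mass at most $\eta$.  Thus
$-\eta\mu_-\le w\le\eta\mu_+$.  Since $\cN\le L/2$, \eqref{eq:Z} gives
\[
 u(x)\ge-\frac14+b(x_*)-\eta\mu_-\qquad(x\ge x_*).
\]
So $\mu_-\le\max\{1/2,\,1/4+\mu_-/2\}$, which forces $\mu_-=1/2$.  The last
displayed bound is then strictly larger than $-1/2$, because either $\eta=0$
or $b(x_*)>0$.  As $u(x_M)=-1/2$, we conclude that $x_M<x_*$.

Now $Z$ increases on $[0,x_M]$, so $u\le1/2$ there.  For $x>x_M$ we have
$u=-\tau+b+w\le\eta+\eta\mu_+$.  Therefore $\mu_+\le1$.  Finally,
$\tau(x_M)=1/2+v(x_M)\le1/2+2\eta\le3/2$.
\end{proof}

\begin{proposition}\label{prop:roots}
For each $\gamma\in[0,\pi/2]$, the system \eqref{eq:bethe} has exactly one
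solution with $\|u\|_\infty\le1$.  It depends analytically on $\gamma$.
\end{proposition}

\begin{proof}
Let $\mathcal S$ be the set of such pairs $(\gamma,\boldsymbol x)$.  The norm
$\|u\|_\infty$ is continuous in $(\gamma,\boldsymbol x)$ when the roots are
positive and distinct.  The roots are bounded by Lemma~\ref{lem:apriori}.  In
a limit they remain positive and distinct, because $Z(0)=0$ and $Z(x_j)=j$.
So $\mathcal S$ is compact.

The Jacobian matrix of \eqref{eq:bethe} is
\[
 Z'(x_j)\delta_{ij}+K(x_j-x_i)-K(x_j+x_i)
 =Z'(x_j)\delta_{ij}+\frac1\pi\int\widehat K(k)\sin kx_i\sin kx_j\,dk .
\]
It is positive definite on $\mathcal S$.  By the implicit function theorem,
the solutions near a point of $\mathcal S$ form an analytic graph over
$\gamma$.  Nearby they satisfy $\|u\|_\infty\le9/8$, and so they belong to
$\mathcal S$ by Lemma~\ref{lem:apriori}.  Thus $\mathcal S\to[0,\pi/2]$ is a
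covering map.  At $\gamma=\pi/2$ we have $\vt_2=0$, and $Z=2L\vt_1$ increases
to $L/2$.  The fibre there is a single point, so every fibre is a single
point.
\end{proof}

\subsection{Identification and analytic continuation}

From now on, $x_1,\ldots,x_M$ are the roots of Proposition~\ref{prop:roots}.

\begin{theorem}\label{thm:formula}
For $0<q\le4$ and $L=2M+1\ge3$,
\begin{equation}\label{eq:formula}
 m_L=\sum_{j=1}^Mf(x_j),\qquad
 f(x)=\frac{1-\cos\gamma\,\cosh2\gamma x}{\sin^2\gamma}.
\end{equation}
At $q=4$, this means $f(x)=\frac12-2x^2$.
\end{theorem}

\begin{proof}
For $0<\gamma\le\pi/2$, put
\[
 \zeta(x)=e^{2\pi\mathrm i\vt_1(x)}
 =\frac{\sin(\gamma/2+\mathrm i\gamma x)}{\sin(\gamma/2-\mathrm i\gamma x)} .
\]
For $z=\zeta(x)$ and $z'=\zeta(y)$, the addition formulas give
\begin{gather*}
 \eps(z)=\frac{2\sin^2\gamma}{\cosh2\gamma x-\cos\gamma}>0,\\
 1+nz+zz'=\frac{\sin\gamma\,\sin(\gamma+\mathrm i\gamma(x-y))}
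 {\sin(\gamma/2-\mathrm i\gamma x)\sin(\gamma/2-\mathrm i\gamma y)} .
\end{gather*}
It follows that $1-n/\eps(z)=f(x)$ and
\[
 \frac{B(z,1/z')}{B(z,z')}=e^{2\pi\mathrm i(\vt_2(y-x)+\vt_2(y+x))}.
\]
So the numbers $\zeta_j=\zeta(x_j)$ satisfy \eqref{eq:bethe-mult}.

First take $\gamma=\pi/2$.  Then $\zeta_j=e^{\mathrm i\pi j/L}$ and
$B(z,z')=\eps(z)+\eps(z')$.  Therefore
\[
 \Phi_{\boldsymbol\zeta}(\beta_0)
 =\prod_{i<j}\bigl(\eps(\zeta_i)+\eps(\zeta_j)\bigr)\,
 \det\Bigl(2\mathrm i\sin\frac{2\pi jk}L\Bigr)_{j,k=1}^M\ne0,
\]
since the rows of the sine matrix are nonzero and orthogonal.  As
$t+t^{-1}=0$, the action of $H$ on $M$ particles is the additive action of
the one-particle operator on its $M$th exterior power.  The one-particle
operator maps into the span of the $L-1$ vectors
$|\{y\}\rangle+t|\{y+1\}\rangle$, and acts on them as the adjacency matrix of
a path.  Its eigenvalues are thus $0$ and $2\cos(\pi k/L)$, $1\le k<L$.  The
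largest sum of $M$ of these is $\sum_j\eps(\zeta_j)$.  By
Lemma~\ref{lem:eigen} and the injectivity of $\iota$, this sum is the top
eigenvalue of $H$ on $V_L$.

That eigenvalue is simple.  By continuity, $\Phi_{\boldsymbol\zeta}$ remains
a nonzero left eigenvector for the top eigenvalue when $\gamma$ is slightly
smaller than $\pi/2$.  There $n^2\ne1$, so Propositions~\ref{prop:PF} and
\ref{prop:contact} give \eqref{eq:formula}.  Both sides of \eqref{eq:formula}
are analytic on $[0,\pi/2)$.  Hence they agree on this whole interval.
\end{proof}

\begin{remark}
For $L=3$ we have $\zeta_1=e^{\mathrm i\pi/3}$, and \eqref{eq:formula} gives
$m_3=1/(1+n)$.  This agrees with the direct computation from
$\Psi=\beta_0+\beta_1$.
\end{remark}

\section{Large widths and the strip exponent}

\begin{theorem}\label{thm:asymptotics}
If $0<q<4$, then $m_L\asymp L^{\nu}$ for odd $L\ge3$.  If $q=4$, then
\begin{equation}\label{eq:q4}
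 m_L=\frac{\log^2L+\log L\,\log\log L}{\pi^2}+O(\log L).
\end{equation}
\end{theorem}

Since $m_L>0$, we may assume that $L$ is large.  Put $X=x_M$.  We have
$\tau(x)\asymp Le^{-\pi x}$ for $x\ge0$, so Lemma~\ref{lem:apriori} gives
\begin{equation}\label{eq:X}
 X=\pi^{-1}\log L+O(1).
\end{equation}
The formula for $\widehat\rho$ gives $\int\rho=1/2$,
$\int\rho(x)\cosh(2\gamma x)\,dx=1/(2\cos\gamma)$ and
$\int x^2\rho(x)\,dx=1/8$.  Hence the term of order $L$ in \eqref{eq:formula}
vanishes:
\begin{equation}\label{eq:bulk}
 \int_0^\infty f\rho=0 .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics} for $q<4$]
Define $g$ on $(0,L/2]$ by $g(\tau(x))=f(x)$.  Then
$g'(\tau(x))=|f'(x)|\cosh(\pi x)/L$, which increases with $x$.  So $g$ is
increasing and concave.  Moreover,
\[
 \int_0^{L/2}g=0,\qquad|g(y)|\le C(L/y)^\nu,\qquad g'(1)\ge cL^\nu .
\]
By \eqref{eq:Z} and Theorem~\ref{thm:formula},
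\[
 m_L=\sum_{i=1}^Mg(y_i),\qquad
 y_i=\tau(x_{M+1-i})=i-\tfrac12+v(x_{M+1-i}).
\]
Since $v\le1$, we have $g(y_i)\le\int_{i+1/2}^{i+3/2}g$ for $i<M$.  As
$\nu<1$, this gives
\[
 m_L\le f(0)+\int_{3/2}^{L/2}g=f(0)-\int_0^{3/2}g\le CL^\nu .
\]

For the lower bound, recall that $v\ge b-\eta/2$ on $(0,\infty)$, and that
$b(\infty)=\eta>0$.  So there is $x_\circ$, independent of $L$, such that
$v\ge\eta/4$ on $[x_\circ,\infty)$.  For a root in this interval,
$g(y_i)\ge g(i-1/2)$.  For the largest root,
$g(y_1)\ge g(1/2)+\eta g'(1)/4$.  For a root below $x_\circ$, we use
$g'\le C/L$ on $[\tau(x_\circ),L/2]$ to get $g(y_i)\ge g(i-1/2)-C/L$.
Finally, concavity gives
\[
 \sum_{i=1}^Mg(i-\tfrac12)\ge\int_0^Mg=-\int_M^{L/2}g\ge-\frac{f(0)}2 .
\]
Adding these bounds yields $m_L\ge cL^\nu-C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:asymptotics} for $q=4$]
Now $K(x)=1/(\pi(1+x^2))$ and $\eta=1/2$.  Each of $F$ and $b'$ is a Cauchy
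kernel convolved with an exponentially decaying function.  Hence both are
$O(1/(1+x^2))$.  Let $\chi$ be the indicator of $[-X,X]$, and let
$(\cdot,\cdot)$ be the integral of a product over $\R$.

We first bound $I(x)=\int_0^xu$.  The function $u^2$ is continuous across the
jumps of $u$, and $(u^2/2)'=uZ'$ elsewhere.  Also $Z'=L/\cosh\pi x+v'$, with
$|v'|\le C$.  Thus
\[
 u=\frac{\cosh\pi x}L\bigl((u^2/2)'-uv'\bigr).
\]
Integration by parts and \eqref{eq:X} give
\begin{equation}\label{eq:I}
 |I(x)|\le Ce^{-\pi(X-|x|)},\qquad|x|\le X .
\end{equation}

We next claim that
\begin{equation}\label{eq:v}
 \bigl\|(v-\tfrac12\sgn)\chi\bigr\|_2\le C .
\end{equation}
Write $v=b+F*(u\chi)+F*(u(1-\chi))$.  The first term differs from
$\frac12\sgn$ by $O(1/(1+|x|))$.  The third is $O(1/(1+X-|x|))$ on $[-X,X]$.
The second equals
\[
 F'*(I\chi)+I(X)\bigl(F(\cdot-X)-F(\cdot+X)\bigr),
\]
which is bounded in $L^2$ by \eqref{eq:I}.  This proves \eqref{eq:v}.

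Put $\lambda(x)=x\chi(x)$.  We have $D(0+)=1/2$, and
$D(x)=\tau(x)\le Ce^{-\pi(x-X)}$ for $x>X$.  By \eqref{eq:formula} and
\eqref{eq:bulk},
\[
 m_L=\int_{(0,\infty)}f\,dD=-\frac14+4\int_0^\infty xD(x)\,dx
 =2(\lambda,D)+O(X).
\]
Let $\delta=\lambda-K*\lambda$.  Pairing \eqref{eq:D-K} with $\lambda$ gives
\[
 2(\lambda,D)=(\lambda,b_0)-(\lambda,u)+(\delta,D).
\]
Since $b_0(x)=1+O(1/(1+x))$ for $x>0$, the first term is $X^2+O(X)$.  The
second is $O(X)$ by \eqref{eq:I}.

For the third, note that $\lambda$ has total variation $4X$.  So the supremum
and the total variation of $\delta$ are $O(X)$.  Also
$|\widehat\delta(k)|\le4X(1-e^{-|k|})/|k|$, and hence $\|\delta\|_2=O(X)$.
With $\varsigma=\chi\sgn$, equation \eqref{eq:Z} gives
\[
 D=\tfrac12\varsigma+(v-\tfrac12\sgn)\chi-u\chi+D(1-\chi).
\]
The last three terms each contribute $O(X)$ to $(\delta,D)$.  This follows,
in order, from \eqref{eq:v} and Cauchy--Schwarz, from \eqref{eq:I} and
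integration by parts, and from $\|D(1-\chi)\|_1\le C$.  For $0<x<X$,
\begin{align*}
 1-K*\varsigma(x)
 &=1-\frac{2\arctan x+\arctan(X-x)-\arctan(X+x)}\pi\\
 &=\frac1\pi\arctan\frac1{X-x}+O\Bigl(\frac1{1+x}\Bigr).
\end{align*}
Therefore
\[
 \tfrac12(\delta,\varsigma)=\int_0^Xx\bigl(1-K*\varsigma(x)\bigr)dx
 =\frac{X\log X}\pi+O(X).
\]
We have shown that $m_L=X^2+\pi^{-1}X\log X+O(X)$.  Substituting
\eqref{eq:X} gives \eqref{eq:q4}.
\end{proof}

\section{From the half-strip to the diagonal one-arm probability}

From now on, $1\le q\le4$.  We use the FKG inequality, the domain Markov
property, duality, and monotonicity in the graph and in the boundary
condition \cite{Gr}.  We also use the following theorem of Duminil-Copin,
Sidoravicius and Tassion \cite{DST}, in the form recalled in the introduction
of \cite{DMT}.  There is $c>0$ such that, for every $s\ge1$, the free measure
on $\Z^2\cap\Lambda_{2s}$ gives probability at least $c$ to an open circuit
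surrounding $\Lambda_s$.

Chaining such circuits has a standard consequence, which we call RSW.
Consider a tube whose length, width and distance from the boundary of the
graph are comparable.  It is crossed lengthwise by an open path with
probability at least $c$, for every boundary condition.  The same holds for
dual-open paths.  We never need an open crossing that touches a free
boundary.  Bounded scales are absorbed in the constants.

\subsection{Comparison and gluing near a free boundary}

The facts in this subsection are of a familiar kind; compare \cite{DMT}.  We
prove them in order to include $q=4$.  Let $(\Half_*,\pi_*)$ be either
$(\Half,\onearm)$ or $(\Half_\diamond,\darm)$.  By lattice symmetries, the
lemmas apply around any vertex of an axis-parallel or diagonal free side.

\begin{lemma}\label{lem:mixing}
Suppose that $G\cap\Lambda_{2s}$ is a subgraph of $\Half_*$ containing $0$
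and no wired vertex.  Given the edges not contained in $\Lambda_{2s}$, the
$\phi_G^\xi$-probability of $\{0\conn\partial\Lambda_s\}$ is at most
$C\pi_*(s)$.  It is at least $c\pi_*(s)$ if $G$ coincides with $\Half_*$ in
$\Lambda_{2s}$.
\end{lemma}

\begin{proof}
Call the event $E$.  Let $\phi^-$ be the free measure on
$\Half_*\cap\Lambda_{2s}$, and let $\phi^+$ be the measure wired on
$\partial\Lambda_{2s}$.  By monotonicity, it suffices to prove
$\phi^+(E)\le C\phi^-(E)$.  Let $E'$ be the event that no open path joins
$\partial\Lambda_s$ to $\partial\Lambda_{2s}$.  Given the edges in
$\Lambda_s$, the half-annulus is dominated by the wired measure on the full
annulus.  So dual RSW gives $\phi^+(E'\mid E)\ge c$.  On $E'$, reveal the
cluster of $\partial\Lambda_{2s}$.  The remaining graph contains
$\Half_*\cap\Lambda_s$ and has free boundary conditions.  Hence
$c\phi^+(E)\le\phi^+(E\cap E')\le\phi^-(E)$.
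\end{proof}

\begin{lemma}\label{lem:gluing}
Suppose that $G$ coincides with $\Half_*$ in $\Lambda_{8s}$ and has no wired
vertex there.  Let $S\subset\Lambda_s$, and let $S'$ avoid the interior of
$\Lambda_{4s}$.  Then $\phi=\phi_G^\xi$ satisfies
\[
 \phi(S\conn S')\ge c\,\phi(S\conn\partial\Lambda_{4s})\,
 \phi(\Lambda_s\conn S').
\]
\end{lemma}

\begin{proof}
Put
\begin{gather*}
 R_1=[-4s,4s]\times[2s,3s],\qquad R_2=[-4s,4s]\times[5s,6s],\\
 R_+=[s,4s]\times[0,4s],\qquad R_-=[-4s,-s]\times[0,4s].
\end{gather*}
Let $V(S)$ be the event that $S$ is connected to a vertical open crossing of
$R_1$ or $R_2$.  Let $E_\pm(S)$ be the event that $S$ is connected to a
horizontal open crossing of $R_\pm$.  Then
\[
 \{S\conn\partial\Lambda_{4s}\}\subset V(S)\cup E_+(S)\cup E_-(S).
\]

We show that $\phi(V(S))\ge c\phi(E_+(S))$.  Condition on the lowest
horizontal open crossing $\mathcal P$ of $R_+$, and on the edges of $R_+$
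below it.  Let $R'=[s,4s]\times[-2s,7s]$, as a subgraph of the whole lattice.
The edges of $R'$ above $\mathcal P$ belong to $G$ and are unrevealed.  Since
$\mathcal P$ is open, their conditional law dominates their law under
$\phi^0_{R'}$.  Apply RSW to a vertical crossing of $[2s,3s]\times[-s,6s]$
under $\phi^0_{R'}$.  With conditional probability at least $c$, an open path
above $\mathcal P$ in this rectangle joins height $6s$ to $\mathcal P$.  Such
a path crosses $R_2$ vertically and meets every horizontal open crossing of
$R_+$.  Apply the FKG inequality for the conditional measure to this event
and $E_+(S)$.  Averaging proves the claim.

The same argument applies to $E_-(S)$.  Thus
$\phi(V(S))\ge c\phi(S\conn\partial\Lambda_{4s})$, and in the same way
$\phi(V(S'))\ge c\phi(\Lambda_s\conn S')$.  Now require horizontal crossings
of $R_1$ and $R_2$, and a vertical crossing of $[-s,s]\times[2s,6s]$.
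Together with $V(S)\cap V(S')$, they connect $S$ to $S'$.  FKG and RSW finish
the proof.
\end{proof}

\begin{corollary}\label{cor:qm}
For $1\le r<R$,
\[
 \pi_*(2R)\asymp\pi_*(R),\qquad\pi_*(R)\asymp\pi_*(r)\,\pi_*(r,R).
\]
\end{corollary}

\begin{proof}
Lemma~\ref{lem:gluing} gives $\pi_*(R)\ge c\pi_*(4s)\pi_*(s,R)$ for $R\ge4s$.
RSW gives $\pi_*(s,16s)\ge c$.  Since $\pi_*$ is decreasing, the first
estimate follows.  So does the lower bound in the second: take $s=r$ if
$R\ge4r$, and use the first estimate otherwise.  The upper bound follows from
Lemma~\ref{lem:mixing} with $s=\lfloor r/2\rfloor$.
\end{proof}

\subsection{Increments of the half-strip observable}

By monotonicity, $\phi_{L,h}(U_j\conn W)$ increases with both $L$ and $h$.

\begin{lemma}\label{lem:sum}
For odd $L\ge3$,
\[
 m_L\le C\sum_{j=1}^L\darm(j),\qquad m_{3L}-m_L\ge cL\darm(L).
\]
\end{lemma}

\begin{proof}
The vertex $U_j$ is at distance $2j$ from $W$.  Lemma~\ref{lem:mixing} and
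Corollary~\ref{cor:qm} give
\begin{equation}\label{eq:p-upper}
 p_L(j)\le C\darm(j),
\end{equation}
and the first bound follows.  If $3j\le L$, apply Lemma~\ref{lem:gluing}
around $U_j$ with $s=\lfloor j/8\rfloor$, $S=\{U_j\}$ and $S'=W$.  The box
$U_j+\Lambda_s$ is connected to $W$ with probability at least $c$.  Indeed,
$\phi_{L,h}$ dominates the restriction of the free measure on a rectangle
extended to the left of $W$, where RSW applies.  With
Lemma~\ref{lem:mixing}, this gives $p_L(j)\ge c\darm(j)$ for $3j\le L$.
Therefore
\[
 m_{3L}-m_L\ge\sum_{M<j\le2M}p_{3L}(j)\ge cL\darm(L).\qedhere
\]
\end{proof}

At $q=4$ we also need an upper bound on increments.  It comes from the
following form of the parafermionic relation \cite{Sm}.  Orient $\Gamma$ with
the primal cluster on its left.  Let $\theta$ be the angle through which its
tangent has turned since the start, counted counterclockwise.  The final
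value of $\theta$ does not depend on the configuration.  Put
\[
 J(\theta)=\nu^{-1}\sin\bigl(\nu(\theta-\pi)\bigr),
\]
which means $\theta-\pi$ when $q=4$.

\begin{lemma}\label{lem:winding}
For every edge $e$ of the graph, the total increment of $J(\theta)$ along the
part of $\Gamma$ in the tile of $e$ has mean zero.
\end{lemma}

\begin{proof}
Changing the state of $e$ pairs the configurations in which $\Gamma$ visits
the tile.  In one of them, $\omega$, the curve uses one quarter circle.  In
the other, $\omega'$, it absorbs a loop and uses both.  So $\omega$ has $n$
times the weight of $\omega'$.  The curves agree before the first entrance
and after the last exit.  Hence both enter with one angle $\theta$ and
finally leave with one angle $\theta\pm\pi/2$.  In $\omega'$, each of the two
turns is by $\mp\pi/2$.  The weighted increments of $e^{\mathrm i\nu\theta}$
thus add up to a multiple of
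\[
 n(t^{\pm1}-1)+(t^{\mp1}-1)+(t^{\pm1}-t^{\pm2})=0 .
\]
This proves the claim for $q<4$.  For $q=4$, the corresponding sum for
$\theta$ is $2(\pm\pi/2)\mp\pi=0$.
\end{proof}

\begin{lemma}\label{lem:increment}
Let $q=4$.  For odd $L\ge3$ and odd $L'\ge3L$,
\[
 m_{L'}-m_L\le CL'\darm(L).
\]
\end{lemma}

\begin{proof}
Work in $G_{L,2M}$.  Let $p^*(k)$ be the probability that $(0,2k-1)$ is
dual-connected to one of the three free sides.  The total turning of $\Gamma$
is zero.  A half circle contributes $\pi$ if it surrounds a primal vertex,
and $-\pi$ if it surrounds a dual vertex.  The tiles contribute zero on
average, by Lemma~\ref{lem:winding}.  Using the reflection $y\mapsto4M-y$, we
obtain
\[
 2\sum_{k=1}^Mp^*(k)=2\sum_{j=1}^M\phi_{L,2M}(U_j\conn W)
 +\sum_{k=1}^{2M}\phi_{L,2M}\bigl((L,2k-1)\conn W\bigr).
\]
By monotonicity and Lemma~\ref{lem:mixing}, the right side is at most
$2m_L+CL\darm(L)$.

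The dual configuration is a critical random-cluster configuration that is
wired on three sides and free on the left.  The map $(x,y)\mapsto(y+1,x)$
carries it to $\mathbb L_\diamond\cap([1,4M+1]\times[0,L])$, wired on all
sides but the bottom.  It sends $(0,2k-1)$ to $U_k$.  This rectangle lies in
$G_{L',h}$ for large $h$, and a path from $U_k$ to $W$ must reach one of its
three wired sides.  Comparison of boundary conditions gives
$p_{L'}(k)\le p^*(k)$.  Hence
\[
 \sum_{k=1}^Mp_{L'}(k)\le m_L+CL\darm(L).
\]
By \eqref{eq:p-upper}, the terms with $k>M$ add at most $CL'\darm(L)$.
\end{proof}

\begin{proposition}\label{prop:diagonal}
For $R\ge1$, one has $\darm(R)\asymp R^{-\sigma}$ if $1\le q<4$, and
$\darm(R)\asymp R^{-1}\log2R$ if $q=4$.
\end{proposition}

\begin{proof}
By Corollary~\ref{cor:qm}, it suffices to treat large odd $R=L$.  Both upper
bounds follow from $cL\darm(L)\le m_{3L}-m_L$ and
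Theorem~\ref{thm:asymptotics}.  For the lower bounds, let $N\ge3$ be odd.
The constants below do not depend on $N$.

If $q<4$, Lemma~\ref{lem:sum} and the upper bound give
\[
 c(NL)^\nu\le m_{NL}\le C\sum_{j\le L}j^{\nu-1}+CNL\darm(L)
 \le CL^\nu+CNL\darm(L).
\]
If $q=4$ and $L\ge N$, then \eqref{eq:q4} and Lemma~\ref{lem:increment} give
\[
 \bigl(2\pi^{-2}\log N-C\bigr)\log L\le m_{NL}-m_L\le CNL\darm(L).
\]
In both cases, a sufficiently large fixed $N$ yields the lower bound.
\end{proof}

\section{From the diagonal boundary to the half-plane one-arm estimate}

It remains to compare the two directions of the boundary.  We use a contour
identity of the type used in \cite{DST,DMT}, on a rectangle placed between
two triangles.  In $\Z^2$, consider the induced subgraphs
\[
 \square_R=\Half\cap\Lambda_R,\qquad
 \triangle_R=\{(x,y)\in\Half:|x|+y\le R\}.
\]
They satisfy $\triangle_R\subset\square_R\subset\triangle_{2R}$.

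\begin{lemma}\label{lem:twopoint}
Let $(\Omega,\pi_*)$ be $(\square_R,\onearm)$ or $(\triangle_R,\darm)$.  Let
$a$ be a vertex on a side of $\Omega$ other than the bottom.  Then
\[
 \phi^0_\Omega(0\conn a)\le C\onearm(R)\pi_*(R).
\]
The reverse bound, with a constant $c$, holds if $a$ is in the middle third
of its side.
\end{lemma}

\begin{proof}
Take $s=\lfloor R/100\rfloor$, and use boxes around $0$ and $a$ aligned with
their sides.  By convexity, $\Omega$ lies in the half-plane bounded by either
side.  The connection requires an arm to distance $s$ at each point, and the
two boxes of radius $2s$ are disjoint.  Lemma~\ref{lem:mixing} and
Corollary~\ref{cor:qm} give the upper bound.

For the lower bound, apply Lemma~\ref{lem:gluing} around $0$ with $S=\{0\}$
and $S'=\{a\}$.  Then apply it around $a$ with $S=\{a\}$ and
$S'=\Omega\cap\Lambda_s$.  Lemma~\ref{lem:mixing} bounds the two arm factors
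from below.  The remaining factor is the probability that the two boxes of
radius $s$ are connected.  It is at least $c$ by RSW.
\end{proof}

\begin{proposition}\label{prop:directions}
For $1\le q\le4$ and $R\ge1$, one has $\onearm(R)\asymp\darm(R)$.
\end{proposition}

\begin{proof}
Let $\Omega$ be one of the rectangles or triangles above, with the measure
$\phi^0_\Omega$.  Declare all other edges of $\Z^2$ closed and draw the
loops.  Let $\Gamma$ now be the outer boundary loop of the cluster of $0$,
started directly below $0$.  Its total turning is $2\pi$.  The proof of
Lemma~\ref{lem:winding} applies without change to each edge of $\Omega$.

The other pieces of $\Gamma$ correspond to directed edges $e=(a,a')$ with
$a\in\Omega$ and $a'\notin\Omega$.  The quarter circle around $a$ in the tile
of $e$ lies on $\Gamma$ exactly when $0\conn a$.  The angle $\theta_e$ at its
midpoint is then deterministic, because the initial part of $\Gamma$ can be
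closed into a simple loop by a fixed path outside $\Omega$.  We may read it
from the configuration with all edges open.  It is $0$ or $2\pi$ if $e$
points down, $\pi/2$ or $3\pi/2$ if $e$ is horizontal, and $\pi$ if $e$
points up.  The increment of $J$ along this quarter circle is
\[
 J(\theta_e+\pi/4)-J(\theta_e-\pi/4)
 =\frac{2\sin(\nu\pi/4)}\nu\,\cos\bigl(\nu(\theta_e-\pi)\bigr),
\]
where the prefactor is $\pi/2$ if $\nu=0$.  The quarter circle containing the
starting point contributes a constant.

Let $\Sigma_{\rm d}$, $\Sigma_{\rm h}$ and $\Sigma_{\rm u}$ be the sums of
$\phi^0_\Omega(0\conn a)$ over the downward, horizontal and upward edges $e$.
The total increment of $J$ is $J(2\pi)-J(0)$.  Taking expectations gives
\[
 \Sigma(\Omega):=\cos\gamma\,\Sigma_{\rm h}(\Omega)+\Sigma_{\rm u}(\Omega)
 =C_q-\cos2\gamma\,\Sigma_{\rm d}(\Omega),
\]
with $C_q$ independent of $\Omega$.  The sum $\Sigma_{\rm d}$ runs over the
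bottom side, so it increases with $\Omega$.  Whatever the sign of
$\cos2\gamma$, the number $\Sigma(\square_R)$ therefore lies between
$\Sigma(\triangle_R)$ and $\Sigma(\triangle_{2R})$.  By
Lemma~\ref{lem:twopoint} and Corollary~\ref{cor:qm},
\[
 \Sigma(\square_R)\asymp R\,\onearm(R)^2,\qquad
 \Sigma(\triangle_R)\asymp\Sigma(\triangle_{2R})\asymp R\,\onearm(R)\darm(R).
\]
Dividing by $R\,\onearm(R)$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Propositions~\ref{prop:diagonal} and \ref{prop:directions}, both
$\onearm(R)$ and $\darm(R)$ have order $R^{-\sigma}$ if $q<4$, and
$R^{-1}\log2R$ if $q=4$.  Corollary~\ref{cor:qm} gives
$\pi_*(r,R)\asymp\pi_*(R)/\pi_*(r)$ in both half-planes.
\end{proof}

\begin{corollary}
For $1\le q\le4$ and $R\ge1$, one has
$\phi^0_\Half(0\conn(R,0))\asymp\onearm(R)^2$.  In particular, along a free
boundary, the critical Potts spin correlation at distance $R$ has order
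$R^{-4/3}$ for three states, and $R^{-2}\log^2(2R)$ for four states.
\end{corollary}

\begin{proof}
The proof of Lemma~\ref{lem:twopoint} applies with $\Omega=\Half$ and
$a=(R,0)$.  By the Edwards--Sokal coupling \cite{Gr}, the spin correlation is
a constant multiple of the connection probability.
\end{proof}

\begin{thebibliography}{99}
\setlength{\itemsep}{2pt}

\bibitem{AQ}
I.~Affleck and S.~Qin,
\emph{Logarithmic corrections in quantum impurity problems},
J. Phys. A \textbf{32} (1999), 7815--7826.

\bibitem{ABBBQ}
F.~C. Alcaraz, M.~N. Barber, M.~T. Batchelor, R.~J. Baxter, and
G.~R.~W. Quispel,
\emph{Surface exponents of the quantum XXZ, Ashkin--Teller and Potts models},
J. Phys. A \textbf{20} (1987), 6397--6409.

\bibitem{ADHLM}
E.~Averous, H.~Duminil-Copin, T.~He, P.~Lammers, and I.~Manolescu,
\emph{Conformal invariance of the planar four-state Potts model and its
random-cluster representation}, arXiv:2610.08507 (2026).

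\bibitem{BBJ}
V.~Brunel, M.~Bocquet, and Th.~Jolicoeur,
\emph{Edge logarithmic corrections probed by impurity NMR},
Phys. Rev. Lett. \textbf{83} (1999), 2821--2824.

\bibitem{Ca}
J.~L. Cardy,
\emph{Conformal invariance and surface critical behavior},
Nuclear Phys. B \textbf{240} (1984), 514--532.

\bibitem{DdV}
C.~Destri and H.~J. de Vega,
\emph{Unified approach to thermodynamic Bethe ansatz and finite size
corrections for lattice models and field theories},
Nuclear Phys. B \textbf{438} (1995), 413--454.

\bibitem{DHN}
H.~Duminil-Copin, C.~Hongler, and P.~Nolin,
\emph{Connection probabilities and RSW-type bounds for the two-dimensional
FK Ising model},
Comm. Pure Appl. Math. \textbf{64} (2011), 1165--1198.

\bibitem{DKKMT}
H.~Duminil-Copin, K.~K. Kozlowski, D.~Krachun, I.~Manolescu, and
T.~Tikhonovskaia,
\emph{On the six-vertex model's free energy},
Comm. Math. Phys. \textbf{395} (2022), 1383--1430.

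\bibitem{DMT}
H.~Duminil-Copin, I.~Manolescu, and V.~Tassion,
\emph{Planar random-cluster model: fractal properties of the critical phase},
Probab. Theory Related Fields \textbf{181} (2021), 401--449;
arXiv:2007.14707.

\bibitem{DST}
H.~Duminil-Copin, V.~Sidoravicius, and V.~Tassion,
\emph{Continuity of the phase transition for planar random-cluster and Potts
models with $1\le q\le4$},
Comm. Math. Phys. \textbf{349} (2017), 47--107.

\bibitem{Gr}
G.~Grimmett, \emph{The Random-Cluster Model}, Springer, Berlin, 2006.

\bibitem{IP}
Y.~Ikhlef and A.~Ponsaing,
\emph{Finite-size left-passage probability in percolation},
J. Stat. Phys. \textbf{149} (2012), 10--36.

\bibitem{O1}
OpenAI,
\emph{Conformal limits of critical square-lattice random-cluster interfaces},
preprint (2026), \texttt{github.com/openai/math}.

\bibitem{O2}
OpenAI,
\emph{Natural occupation measures for critical square-lattice FK interfaces},
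preprint (2026), \texttt{github.com/openai/math}.

\bibitem{Sm}
S.~Smirnov,
\emph{Conformal invariance in random cluster models. I. Holomorphic fermions
in the Ising model},
Ann. of Math. \textbf{172} (2010), 1435--1467.

\bibitem{Su}
B.~Sutherland,
\emph{Two-dimensional hydrogen bonded crystals without the ice rule},
J. Math. Phys. \textbf{11} (1970), 3183--3186.

\bibitem{YY}
C.~N. Yang and C.~P. Yang,
\emph{One-dimensional chain of anisotropic spin-spin interactions. I},
Phys. Rev. \textbf{150} (1966), 321--327.

\bibitem{Z}
W.~Zhou,
\emph{An exact strip observable and the half-plane one-arm probability for
critical bond percolation on the square lattice},
arXiv:2609.18421 (2026).

\end{thebibliography}
\end{document}
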